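# The Franks–Handel centralizer theorem in every isotopy class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Franks and Handel proved that if $f$ is isotopic to a pseudo-Anosov map, then every isotopically trivial homeomorphism commuting with $f$ preserves each component of each fibre of Fathi's semiconjugacy. We extend this to homeomorphisms that are pseudo-Anosov relative to a finite set, without assuming that the commuting maps preserve that set. Such homeomorphisms occur in every isotopy class. In positive genus, the full centralizer is virtually $\langle f\rangle\times N$, where $N$ preserves every fibre component. On the sphere we determine exactly when this holds. We also prove that in genus at least 3, no finite-index subgroup of the mapping class group is realized by area-preserving homeomorphisms.

## 1. Introduction

Throughout, $S$ is a closed connected oriented surface, and $\mathrm{Homeo}(S)$ has the uniform topology. The map called $f$ always preserves orientation.

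### Previous results

Suppose $S$ has genus at least 2 and $f$ is isotopic to a pseudo-Anosov map. Fathi [Fat] constructed a semiconjugacy $\Theta$ from a lift of $f$ to a map of a product of two $\mathbb R$-trees. Extending a result of Markovic [Ma] for the torus, Franks and Handel [FH1, Theorem 1.2] proved:

> If $g$ commutes with $f$ and is isotopic to the identity, then the identity lift of $g$ preserves each component of each fibre of $\Theta$.

Markovic [Ma] and Chen–Markovic [CM, Theorem 6.3] proved versions in which $f$ is Anosov or pseudo-Anosov on a subsurface and $g$ is isotopically trivial there. See also [LC, FH2].

García-Sassi and Tal [GT] recently studied the underlying decomposition intrinsically. In positive genus they constructed it for every $f$ that is pseudo-Anosov *relative to a finite invariant set* $X$. This includes many maps isotopic to the identity or to a Dehn twist. A homeomorphism commuting with such an $f$ need not have any power that preserves $X$, so the theorems above do not apply to it. We remove this restriction.

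### Definitions

Call $(f,X)$ a **pseudo-Anosov pair** if $X$ is a finite, possibly empty, $f$-invariant set, $\chi(S\setminus X)<0$, and $f$ is isotopic rel $X$ to a pseudo-Anosov map of $(S,X)$.

Call a finite set $Z$ **admissible** if $S$ has positive genus or $|Z|\ge3$. Let $P_Z\to S$ be the universal cover of the orbifold with a cone point of order 4 at each point of $Z$. It is a plane, and $P_\emptyset=\tilde S$. Give it a lifted path metric.

If $\chi(S\setminus Z)<0$, the deck group $\Lambda_Z$ is a cocompact Fuchsian group. A map isotopic to the identity rel $Z$ then has a unique lift commuting with $\Lambda_Z$, its **identity lift**.

Suppose $f(Z)=Z$, and let $F$ be a lift of $f$ to $P_Z$. Following [GT], a continuum $K\subset P_Z$ is **dynamically bounded** if
$$\sup_{n\in\mathbb Z}\operatorname{diam}F^nK<\infty .$$
Lying in a common dynamically bounded continuum is an equivalence relation $\sim$. We call its equivalence classes simply **classes**, and their projections to $S$ **cells**. The cells form a partition $\mathcal D(f,Z)$ of $S$, independent of the lift and the metric. Clearly
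$$\mathcal D(f^k,Z)=\mathcal D(f,Z)\quad(k\ne0),\qquad \mathcal D(hfh^{-1},hZ)=h\,\mathcal D(f,Z).$$

For a pseudo-Anosov pair $(f,\emptyset)$, the classes are exactly the components of the fibres of $\Theta$ (see after Lemma 2.1). For any pseudo-Anosov pair in positive genus, $\mathcal D(f,X)=\mathcal D(f,\emptyset)$ (Lemma 2.2).

### New results

**Theorem 1.** *Let $(f,X)$ be a pseudo-Anosov pair. Let $\Gamma\le\mathrm{Homeo}(S)$ be any group with $f$ in its centre, for example the full centralizer of $f$. Let $N\le\Gamma$ consist of the elements that preserve every cell of $\mathcal D(f,X)$.*

*If $S$ has positive genus, then $\langle f\rangle\times N$ has finite index in $\Gamma$. If $S$ is the sphere, the same conclusion holds if and only if*
$$\inf\{d(gx,gy): g\in\Gamma,\ x,y\in X,\ x\ne y\}>0. \tag{$*$}$$

**Theorem 2.** *Let $(f,X)$ be a pseudo-Anosov pair, and let $Z\subset X$ be $f$-invariant with $\chi(S\setminus Z)<0$. The following are equivalent.*

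1. *The mapping class of $f$ rel $Z$ has infinite order.*
2. *For every $g$ that commutes with $f$ and is isotopic to the identity rel $Z$, the identity lift of $g$ preserves every class in $P_Z$.*

The Franks–Handel theorem is the case $X=Z=\emptyset$. Taking $Z=\emptyset$ and $X$ arbitrary extends its conclusion to all mapping classes of infinite order. For classes of finite order that conclusion is false, and Theorem 1 replaces it.

**Corollary 3.** *Let $f$ be a torus homeomorphism isotopic to the identity, with a lift $F$ whose rotation set $\rho(F)$ has nonempty interior. There is $m\ge1$ with the following property. If $g$ commutes with $f$ and is isotopic to the identity, then every lift $G$ of $g$ satisfies*
$$\rho(G)=\tfrac1m\big(k\,\rho(F)+v\big)\quad\text{for some }k\in\mathbb Z,\ v\in\mathbb Z^2 .$$

Hensel and Le Roux [HL] showed that the rotation set of such an $f$ is determined up to scale by its fixed points in the boundary of the fine curve graph. For commuting maps, Corollary 3 shows that the scale is rational, with bounded denominator.

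It is enough for $f$ to have a single pseudo-Anosov piece.

**Theorem 4.** *Let $S$ have genus at least 2, and let $C$ be the centralizer of $f$ in $\mathrm{Homeo}(S)$. Suppose that, relative to some finite invariant set, the Nielsen–Thurston decomposition of $f$ has a pseudo-Anosov piece that is not contained in a disc. Let $\Sigma$ be the end compactification of the cover of $S$ associated with this piece.*

*Then a finite-index subgroup of $C$ lifts faithfully to $\Sigma$, and a power $f^q$ lifts to a pseudo-Anosov pair. If $N$ is the group of elements whose lifts preserve every cell of this pair, then $\langle f^q\rangle\times N$ has finite index in $C$. In particular, some homomorphism $C\to\mathbb Z$ is nonzero on $f$.*

Theorems of this kind originate in the realization problem for the mapping class group $\mathrm{Mod}(S)$. Markovic [Ma] and Markovic–Šarić [MS] used torsion to show that $\mathrm{Mod}(S)$ does not lift to $\mathrm{Homeo}(S)$ in genus at least 2. Farb [Far, Question 6.6] asked about finite-index subgroups. Chen and Markovic [CM] showed that the Torelli group has no area-preserving realization in genus at least 6, and left finite-index subgroups open even in the area-preserving setting.

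**Theorem 5.** *Let $S$ have genus at least 3, and let $\mu$ be a finite Borel measure of full support. No finite-index subgroup of $\mathrm{Mod}(S)$ lifts to the group of $\mu$-preserving homeomorphisms.*

Its proof uses the case $Z=X$ of Theorem 2. We do not settle Farb's question without an invariant measure.

### Standard tools

We use Nielsen–Thurston theory [FLP, FM] and the following facts.

* **(T1)** In the group $\mathrm{Homeo}(S,X)$ of maps preserving $X$, isotopy classes are open and closed. The map $h\mapsto hX$ from $\mathrm{Homeo}(S)$ to the configuration space of $|X|$ points has continuous local sections.
* **(T2)** A pseudo-Anosov class generates a finite-index subgroup of its centralizer in $\pi_0\mathrm{Homeo}(S,X)$ (McCarthy; see [Iv]).
* **(T3)** An upper semicontinuous decomposition of $S$ into cellular continua has quotient homeomorphic to $S$ (Moore). The quotient map is a homotopy equivalence over every open set [Da].
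* **(T4)** A locally compact group acting faithfully and continuously on a connected surface is a Lie group [MZ]. This also follows from [Pa].
* **(T5)** On an orientable finite-type surface of negative Euler characteristic, a finite-order homeomorphism homotopic to the identity is the identity.

## 2. Classes and cells

In positive genus, Lemma 2.2 and the construction and expansiveness of the quotient in Lemma 2.3 are due to García-Sassi and Tal [GT]. We give proofs that also cover the sphere.

Fix a pseudo-Anosov pair $(f,X)$ with pseudo-Anosov representative $\alpha$ and dilatation $\lambda>1$. Lift the singular flat metric and the foliations of $\alpha$ to each $P_Z$ with $Z\subset X$. Points over $X$ count as singular. Write $P=P_X$ and $\Lambda=\Lambda_X$, and let $p:P\to S$ be the projection.

All cone angles in $P$ are at least $2\pi$. The transverse measures define pseudometrics $d^s,d^u$ on $P$. The geodesic $[x,y]$ realizes both, so
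$$\max(d^s,d^u)\le d\le d^s+d^u.$$

Fix a lift $A$ of $\alpha$. It multiplies $d^u$ by $\lambda$ and $d^s$ by $\lambda^{-1}$. Every $f'$ isotopic to $\alpha$ rel $X$ has a unique lift $F'$ inducing the same automorphism of $\Lambda$ as $A$. This **preferred lift** depends continuously on $f'$. Hence
$$c(f')=\sup_{x\in P}\max_{\pm} d(F'^{\pm1}x,A^{\pm1}x)$$
is bounded on compact sets of such maps $f'$.

The first lemma is the usual shadowing estimate.

**Lemma 2.1.** *Let $F,F'$ be preferred lifts with $c(f),c(f')\le c$, and let $x,y\in P$. Then $\min(d^s,d^u)(F^nx,F'^ny)$ is bounded over $n\in\mathbb Z$. If $d(F^nx,F'^ny)$ is bounded, then it is at most $4c/(\lambda-1)$ for all $n$.*

*Proof.* Let $u_n$ and $s_n$ be the two pseudodistances. The inequalities $s_{n+1}\le\lambda^{-1}s_n+2c$ and $u_{n-1}\le\lambda^{-1}u_n+2c$ give the first claim. We also have $u_{n+1}\ge\lambda u_n-2c$ and $s_{n-1}\ge\lambda s_n-2c$. So if either sequence ever exceeds $2c/(\lambda-1)$, it is unbounded. ∎

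Suppose $X=\emptyset$. The shadowing characterization of $\Theta$ in [FH1] says that $\Theta x=\Theta y$ exactly when $d(F^nx,F^ny)$ is bounded. Thus every dynamically bounded continuum lies in a fibre. By Lemma 2.1, every component of a fibre is a dynamically bounded continuum. So the classes are the fibre components.

We will use the following observation.

**(L)** Let $q$ be the quotient map of a proper discrete group action on $P$, and let $K$ be a continuum in the quotient. Then every compact component of $q^{-1}K$ maps onto $K$.

Indeed, such a component is a decreasing intersection of compact, relatively open subsets of $q^{-1}K$. The image of each of these is open and closed in $K$.

**Lemma 2.2.** *Let $Z\subset X$ be admissible and $f$-invariant, and let $q:P\to P_Z$ be the quotient by $\ker(\Lambda\to\Lambda_Z)$. Every dynamically bounded continuum in $P_Z$ is the image of one in $P$, and has diameter at most $D=4c(f)/(\lambda-1)$. Consequently $\mathcal D(f,Z)=\mathcal D(f,X)$.*

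*Proof.* Recall that every infinite half-leaf is dense in $S$, and that no leaf joins two singular points.

*Step 1: no infinite half-leaf in $P_Z$ is bounded.* The accumulation set $\Omega$ of a bounded half-leaf is compact and projects onto $S$. By Baire's theorem it has interior. Its frontier is compact, nowhere dense, and saturated away from the singularities. The frontier separates the plane, so it contains a regular point, and hence an infinite half-leaf. The accumulation set of this half-leaf again has interior, a contradiction.

*Step 2: for every $R$ there is $R'$ such that, if $x,y$ lie in a connected set whose $q$-image has diameter at most $R$, then $\operatorname{diam}q[x,y]\le R'$.* After applying a deck transformation, we may assume that this image lies in a fixed polygonal disc $B$ whose boundary avoids the singularities. We may also assume that $x,y$ lie in a fixed component $\hat B$ of $q^{-1}B$.

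The stabilizer of $\hat B$ in $\ker(\Lambda\to\Lambda_Z)$ acts cocompactly on $\hat B$, so it is finitely generated. Finitely generated subgroups of cocompact Fuchsian groups are quasiconvex. Hence $[x,y]$ lies within a uniformly bounded distance of $\hat B$. Since $q$ is 1-Lipschitz, the claim follows.

*Step 3: for $x,y$ as in Step 2, $d(x,y)$ is bounded in terms of $R$ and $\min(d^s,d^u)(x,y)$.* Otherwise there are arbitrarily long geodesics with bounded $d^s$-length, say, whose $q$-images have diameter at most $R'$. They have subsegments whose lengths tend to infinity and whose $d^s$-lengths tend to zero. After translating these, we may pass to a limit. The limit is a geodesic ray of zero $d^s$-length with bounded $q$-image. It runs along leaves and meets at most one singularity, contradicting Step 1.

*Conclusion.* Let $K\subset P_Z$ be dynamically bounded, let $\hat K$ be a component of $q^{-1}K$, and let $x,y\in\hat K$. By Step 3 and the first part of Lemma 2.1, $d(F^nx,F^ny)$ is bounded. By the second part, it is at most $D$. So $\hat K$ is compact and dynamically bounded, and $q\hat K=K$ by (L). Conversely, $q$ maps dynamically bounded continua to dynamically bounded continua. ∎

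Put $\mathcal D=\mathcal D(f,X)$, and let $\pi:S\to\bar S=S/\mathcal D$ be the quotient map. If $g$ permutes the cells, write $\bar g$ for the induced homeomorphism of $\bar S$.

**Lemma 2.3.** *Let $Z\subset X$ be admissible and $f$-invariant.*

* **(a)** *The classes in $P_Z$ are nonseparating continua of diameter at most $D$, and $\sim$ is a closed relation.*
* **(b)** *$\mathcal D$ is an upper semicontinuous cellular decomposition, so $\bar S\cong S$. No cell contains two points of $X$.*
* **(c)** *There is an isomorphism $\pi_1(S\setminus Z)\cong\pi_1(\bar S\setminus\pi Z)$ that identifies the outer actions of $g$ and $\bar g$, for every $g$ preserving $Z$ and permuting the cells.*
* **(d)** *There are $\delta,D'>0$ such that, if $C\subset S$ is a continuum with $\operatorname{diam}\pi C\le\delta$, then every component of $p^{-1}C$ has diameter at most $D'$ and maps onto $C$.*
* **(e)** *The group $\langle\bar f\rangle$ is infinite and discrete. Every nondegenerate continuum in $\bar S$ has an $\bar f$-iterate of diameter greater than $\delta$.*
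* **(f)** *If $g$ commutes with $f$ and preserves $Z$ and every cell, then some lift of $g$ to $P_Z$ preserves every class and commutes with $\Lambda_Z$.*

*Proof.* (a) By Lemma 2.2, a class and all its iterates have diameter at most $D$. Therefore the following are dynamically bounded continua: the closure of a class, the result of filling in its holes, and any Hausdorff limit of classes. This gives (a).

(b) Upper semicontinuity follows from (a). The stabilizer $H\le\Lambda$ of a class $K\subset P$ is finite, so it is a group of rotations about one point. Choose a bounded $H$-invariant open neighbourhood $V$ of $K$ with $\gamma V\cap V=\emptyset$ for all $\gamma\notin H$. Then $V/H$ embeds in $S$. The continuum $K/H$ does not separate the plane $P/H$, so it is cellular, and hence so is $p(K)$. A class containing two branch points would have infinite stabilizer, which proves the last claim.

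(c) By (b) and (T3), both maps
$$S\setminus Z\ \hookleftarrow\ S\setminus\pi^{-1}\pi Z\ \to\ \bar S\setminus\pi Z$$
are homotopy equivalences.

(d) With $V$ as in (b), the sets $\{z\in\bar S:\pi^{-1}z\subset p(V)\}$ form an open cover of $\bar S$. Choose a finite subcover, take $\delta$ smaller than its Lebesgue number, and apply (L).

(e) By (c), no nonzero power of $\bar f$ is isotopic to the identity rel $\pi X$. With (T1), this gives the first claim. Now suppose all iterates of a continuum $\bar C$ have diameter at most $\delta$. By (d), the continuum $\pi^{-1}\bar C$ has a dynamically bounded lift. So $\bar C$ is a point.

(f) Let $G$ be any lift of $g$. It permutes the classes. A class with nontrivial stabilizer contains a branch point, by the Cartwright–Littlewood fixed point theorem. Such classes therefore form a locally finite family of disjoint nonseparating continua, and the complement $U$ of their union is connected.

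The closed sets $A_\gamma=\{x:Gx\sim\gamma x\}$, for $\gamma\in\Lambda_Z$, form a locally finite cover of $P_Z$ and are pairwise disjoint on $U$. So one of them contains $U$. After changing the lift, $U\subset A_1$. Every class meets $\overline U$, so $G$ preserves every class. Each commutator $[G,\gamma]$ is then a deck transformation preserving every class, so it is trivial. ∎

**Lemma 2.4.** *If $X'$ is $f$-invariant and close enough to $X$ in the configuration space of $|X|$ points, then $\mathcal D(f,X')=\mathcal D(f,X)$.*

*Proof.* The map $\phi=f^{|X|!}$ fixes $X\cup X'$ pointwise. Pass from $X$ to $X'$ by replacing one point at a time. Each intermediate set has the form $hX$ with $h$ close to the identity. By (T1), $h^{-1}\phi h$ is isotopic to $\phi$ rel $X$, so $(\phi,hX)$ is a pseudo-Anosov pair.

Two consecutive sets share $|X|-1$ points. These form an admissible set, because $|X|\ge4$ on the sphere. By Lemma 2.2, consecutive sets give the same partition. ∎

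## 3. A normal form for commuting maps

Let $\Gamma$ be as in Theorem 1. Every $(f,gX)$ with $g\in\Gamma$ is a pseudo-Anosov pair. This prevents the points of $gX$ from colliding.

**Lemma 3.1.** *Condition $(*)$ holds if $S$ has positive genus, or if $\Gamma$ preserves a subset of $X$ with at least three points.*

*Proof.* Otherwise there are $g_i\in\Gamma$ such that $g_ix$ converges for every $x\in X$, and at least two of the limits equal the same point $z$. Let $\phi$ be a positive power of $f$ that fixes $X$ pointwise. Then $\phi$ fixes $z$ and every point of every $g_iX$.

Choose a closed disc $B$ around $z$ that contains no other limit point. Choose smaller closed discs $B'$ and $B''$ around $z$ with
$$B'\cup\phi B'\subset\operatorname{int}B,\qquad B''\subset\operatorname{int}(B'\cap\phi B').$$
For large $i$ we have $g_iX\cap B\subset B''$. The curves $\partial B'$ and $\phi(\partial B')$ are both essential in the annulus $\operatorname{int}B\setminus B''$, so they are isotopic in $S\setminus g_iX$.

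One side of $\partial B'$ contains at least two marked points. The other side has positive genus or contains at least two marked points. So $\phi$ fixes the isotopy class of an essential curve in $S\setminus g_iX$. This is impossible for a pseudo-Anosov class. ∎

**Proposition 3.2.** *Assume $(*)$. There are a compact set $\mathcal K\subset\mathrm{Homeo}(S)$ and a constant $M$ such that every $g\in\Gamma$ can be written*
$$g=h\,w\,f^k.$$
*Here $h\in\mathcal K$, $k\in\mathbb Z$, and $w$ is isotopic to the identity rel $X$, with identity lift $W$ satisfying $d(x,Wx)\le M$ for all $x\in P$.*

*Proof.* By $(*)$, the sets $gX$ lie in a compact part of the configuration space. By (T1), there is a compact set $\mathcal K_0$ such that every $g\in\Gamma$ equals $h_0u$, with $h_0\in\mathcal K_0$ and $u\in\mathrm{Homeo}(S,X)$. Since $g$ commutes with $f$,
$$ufu^{-1}=h_0^{-1}fh_0 .$$
These maps lie in a compact subset of $\mathrm{Homeo}(S,X)$, and hence in finitely many isotopy classes. So the classes $[u]$ lie in finitely many left cosets of the centralizer of $[f]$.

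By (T2), there are $v_1,\dots,v_r\in\mathrm{Homeo}(S,X)$ such that every $u$ has the form $v_jwf^k$, with $w$ isotopic to the identity rel $X$. Put $h=h_0v_j$ and $\mathcal K=\bigcup_j\mathcal K_0v_j$.

The map $hw=gf^{-k}$ commutes with $f$. Hence
$$f':=wfw^{-1}=h^{-1}fh$$
lies in a fixed compact subset of the isotopy class of $f$ rel $X$. Thus $c(f),c(f')\le c$ for some $c$ independent of $g$.

The preferred lift of $f'$ is $F'=WFW^{-1}$. Since $W$ commutes with $\Lambda$, the distance
$$d(F^nx,F'^nWx)=d(F^nx,WF^nx)$$
is bounded in $n$. Lemma 2.1 now gives $d(x,Wx)\le M:=4c/(\lambda-1)$. ∎

## 4. The centralizer theorems

### Proof of Theorem 1

Assume $(*)$, which is automatic in positive genus by Lemma 3.1.

**Step 1: a finite-index subgroup permutes the cells.** By Proposition 3.2 and (T1), every limit of sets $gX$ has the form $hX$, where $h\in\mathcal K$ and $h^{-1}fh$ is isotopic to $f$ rel $X$. So $(f,X')$ is a pseudo-Anosov pair for every $X'$ in the compact set $\overline{\{gX:g\in\Gamma\}}$.

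By Lemma 2.4, the partition $\mathcal D(f,X')$ is locally constant on this set. Hence there are only finitely many partitions $g\mathcal D=\mathcal D(f,gX)$. Replace $\Gamma$ by the stabilizer of $\mathcal D$, which has finite index and contains $f$ and $N$. Then $g\mapsto\bar g$ is a homomorphism with kernel $N$.

**Step 2: equicontinuity modulo $f$.** Let $E\subset\Gamma$ be the set of elements $hw=gf^{-k}$ given by Proposition 3.2, so that $\Gamma=E\langle f\rangle$. We claim that the family $\{\bar g^{\pm1}:g\in E\}$ is equicontinuous.

Suppose not. Taking preimages of small discs in $\bar S$, we find $g_i=h_iw_i\in E$ and continua $C_i\subset S$ such that one of the sequences
$$\operatorname{diam}\pi(C_i),\qquad \operatorname{diam}\pi(g_iC_i)$$
tends to zero and the other stays away from zero. Pass to a subsequence with $h_i\to h$, $C_i\to C$ and $w_iC_i\to C'$. Then $g_iC_i\to hC'$.

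Put $f_i=w_ifw_i^{-1}=h_i^{-1}fh_i$. These maps converge to $f_\infty=h^{-1}fh$, and their preferred lifts $F_i$ converge to the preferred lift $F_\infty$. Since $g_iX\to hX$, Lemma 2.4 gives $\mathcal D(f,hX)=\mathcal D$, that is, $\mathcal D(f_\infty,X)=h^{-1}\mathcal D$. So exactly one of the following holds:

* (i) $C$ lies in a cell of $(f,X)$;
* (ii) $C'$ lies in a cell of $(f_\infty,X)$.

Apply Lemma 2.3(d) to $f$ in case (i), and to $f_\infty$ in case (ii). Since $W_i$ moves points by at most $M$, we obtain continua $\hat C_i\subset P$ mapping onto $C_i$ such that both $\hat C_i$ and $W_i\hat C_i$ stay in a compact set. Pass to limits $\hat C$ and $\hat C'$. These map onto $C$ and $C'$.

The preimage of a cell is a locally finite disjoint union of classes. So (i) holds if and only if $\hat C$ is dynamically bounded for $F$, and (ii) holds if and only if $\hat C'$ is dynamically bounded for $F_\infty$. But $F_i^nW_i=W_iF^n$, and letting $i\to\infty$ gives
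$$\big|\operatorname{diam}F_\infty^n\hat C'-\operatorname{diam}F^n\hat C\big|\le2M\qquad(n\in\mathbb Z).$$
Thus (i) and (ii) are equivalent, a contradiction.

**Step 3: discreteness.** Let $L$ be the closure of the image of $\Gamma$ in $\mathrm{Homeo}(\bar S)$. By Step 2 and the Arzelà–Ascoli theorem, the image of $E$ has compact closure $L_0$. By Lemma 2.3(e), the central subgroup $\langle\bar f\rangle$ is discrete, and hence closed. It follows that $L=L_0\langle\bar f\rangle$. Therefore $L/\langle\bar f\rangle$ is compact and $L$ is locally compact. By (T4), $L$ is a Lie group.

Let $\varphi_t$ be a one-parameter subgroup of $L$. For small $\varepsilon>0$, all the orbit segments $\{\varphi_tz:|t|\le\varepsilon\}$ have diameter at most $\delta$. The map $\bar f$ permutes these segments, so they are points by Lemma 2.3(e). Thus $\varphi_t$ is trivial.

Hence $L$ is discrete, and $L/\langle\bar f\rangle$ is finite. So $\langle f\rangle N$ has finite index in $\Gamma$. The product is direct because $\bar f$ has infinite order.

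**Necessity of $(*)$.** The group $\langle f\rangle N$ sends distinct points of $X$ into distinct members of a fixed finite family of disjoint compact cells. So it satisfies $(*)$, and so does any group containing it with finite index. ∎

*Example.* Condition $(*)$ can fail on the sphere. Let $f_0$ be supported in a disc $B$ and realize a pseudo-Anosov braid on three points. Let $g$ be a north–south map for which the discs $g^kB$ are disjoint. Then $f=\prod_{k\in\mathbb Z}g^kf_0g^{-k}$ commutes with $g$. It is pseudo-Anosov relative to the three points and one pole, and $\langle f,g\rangle$ violates $(*)$.

### Proof of Theorem 2

Assume (1), and let $g$ be as in (2). By Lemma 3.1, the group $\langle f,g\rangle$ satisfies $(*)$. By Lemma 2.2, $\mathcal D=\mathcal D(f,Z)$, so $g$ permutes the cells. Theorem 1 gives $\bar g^m=\bar f^k$ for some $m\ge1$ and $k\in\mathbb Z$.

By Lemma 2.3(c), the mapping class of $\bar g$ rel $\pi Z$ is trivial, while that of $\bar f$ has infinite order. So $k=0$, and $\bar g=\mathrm{id}$ by (T5). Lemma 2.3(f) now gives (2).

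Conversely, suppose $f^k$ is isotopic to the identity rel $Z$ for some $k\ge1$. Then $g=f^k$ violates (2), because $\bar f$ has infinite order. ∎

### Proof of Corollary 3

By Llibre–MacKay [LM], $f$ is pseudo-Anosov relative to a finite invariant set. Its centralizer $\Gamma$ permutes the cells of $\mathcal D=\mathcal D(f,\emptyset)$, so $\langle f\rangle N$ is normal in $\Gamma$. Let $m$ be its index.

Then $g^m=f^ku$ with $u\in N$. By Lemma 2.3(f), $u$ has a lift $U$ to $\mathbb R^2$ that preserves every class. We have $G^m=F^kU+v$ for some $v\in\mathbb Z^2$. Hence $G^{mn}x-nv\sim F^{kn}x$ for all $x$ and $n$. The classes have uniformly bounded diameter, so $m\rho(G)=k\rho(F)+v$. ∎

### Proof of Theorem 4

Let $X$ be the finite set and $Y$ the piece. Choose a power $\phi=f^q$ that fixes $X$ pointwise and preserves, up to isotopy, $Y$ and each of its boundary curves.

Add to $Y$ its complementary discs. Delete from $X$ all but one point in each of these discs, and all points outside the enlarged $Y$. Now $Y$ is incompressible in $S$, it is not a disc, it contains $X$, and the class of $\phi$ is pseudo-Anosov on $Y\setminus X$.

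An essential curve in $S\setminus X$ whose class is fixed by $\phi$ can be isotoped off $Y$. It therefore cannot bound a disc containing a point of $X$, since that disc would contain $Y$. So the proof of Lemma 3.1 shows that $C$ satisfies $(*)$ for $X$.

The first paragraph of the proof of Proposition 3.2 now writes every $g\in C$ as $hu$, where $h$ lies in a fixed compact set and the class of $u\in\mathrm{Homeo}(S,X)$ centralizes $[\phi]$. The centralizer of $[\phi]$ permutes the finitely many pseudo-Anosov pieces. After enlarging the compact set, we may therefore assume that $[u]$ preserves $Y$.

It follows that the conjugacy class of $H=\pi_1Y\le\pi_1S$ has a finite $C$-orbit. Let $\Gamma$ be its stabilizer. Since $H$ is its own normalizer, every homeomorphism $g$ preserving this conjugacy class has a unique lift to $\tilde S/H$. This lift extends to a homeomorphism $g_\Sigma$ of $\Sigma$. The assignment $g\mapsto g_\Sigma$ is a continuous injective homomorphism.

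Let $X_\Sigma$ consist of the ends, together with the points over $X$ in the compact core lift of $Y$. The complement of this lift in $\Sigma$ is a union of discs, each containing one point of $X_\Sigma$. So $(\phi_\Sigma,X_\Sigma)$ is a pseudo-Anosov pair.

For $g=hu\in\Gamma$ we have $u_\Sigma X_\Sigma=X_\Sigma$, and $h_\Sigma$ lies in a fixed compact set. Hence the lifted group satisfies $(*)$, and Theorem 1 applies.

Finally, the transfer of the projection $\langle\phi\rangle\times N\to\mathbb Z$ is a homomorphism $C\to\mathbb Z$. Its value on the central element $\phi$ is the index of $\langle\phi\rangle\times N$ in $C$. ∎

## 5. Proof of Theorem 5

The idea of confining a Dehn twist to an annulus by means of commuting Anosov or pseudo-Anosov maps comes from [Ma, CM]. We combine it with mean rotation numbers and the following two theorems.

* **Poincaré–Birkhoff theorem** (Kerékjártó; see [Gu]). Suppose a homeomorphism of the closed annulus, isotopic to the identity, has a lift that moves the two boundary lines in opposite directions. Then it has a fixed point, or some essential simple loop is disjoint from its image.
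* **Koropecki–Le Calvez–Nassiri** [KLN]. Let $h$ be an orientation-preserving nonwandering homeomorphism of the plane, and let $U$ be a bounded invariant open disc. If $h$ has a fixed point in $\partial U$, then its prime end rotation number on $U$ is $0\in\mathbb R/\mathbb Z$.

Suppose that a group $\Gamma$ of $\mu$-preserving homeomorphisms maps isomorphically onto a finite-index subgroup of $\mathrm{Mod}(S)$.

**Setup.** Give $S$ a hyperbolic metric. Let $c$ be a nonseparating simple closed geodesic, and let $Y$ be $S$ cut along $c$. Thus $Y$ has genus at least 2 and two boundary curves. Let $\tau$ generate the stabilizer of a lift $\tilde c$. Put $\mathbb A=\tilde S/\langle\tau\rangle$, with ends $e_0$ and $e_1$.

Let $\mathcal G$ be the group of lifts of elements of $\Gamma$ that commute with $\tau$. It acts on $\mathbb A$, preserving each end and the lifted measure, which we also call $\mu$. By Nielsen's boundary extension, it acts on the closed strip $\overline{\mathbb H^2}\setminus\operatorname{Fix}\tau$.

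Let $\xi$ be the orthogonal projection of this strip to $\tilde c\cong\mathbb R$, normalized so that $\xi\tau=\xi+1$. For $G\in\mathcal G$, the function $\xi G-\xi$ descends to a bounded function on $\mathbb A$.

For $i=0,1$, let $\Omega_i$ be the component of the preimage of $S\setminus c$ that is adjacent to $\tilde c$ on the side of $e_i$. Let $H_i$ be its stabilizer in $\pi_1S$.

Choose $n\ge4$ and $t\in\Gamma$ representing the $n$th power of the Dehn twist about $c$. It has a lift $T_i$ commuting with $H_i$. After replacing $\tau$ by its inverse if necessary, $T_1=\tau^{-n}T_0$. Thus $T_0$ has translation numbers $0$ and $n$ on the two boundary lines.

Each $G\in\mathcal G$ covers a map commuting with $t$, so $GT_0G^{-1}=\tau^jT_0$ for some $j$. Comparing translation numbers gives $j=0$. So $T_0$ is central in $\mathcal G$. Write $T$ for the map it induces on the sphere $S^2=\mathbb A\cup\{e_0,e_1\}$.

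**Step 1: every homomorphism $\mathcal G\to\mathbb R$ vanishes on $T_0$ and $\tau$.** This is a standard transfer argument; compare [Pu].

The action on $\pi_1S$ identifies $\mathcal G$ with a finite-index subgroup of the stabilizer $\mathcal S$ of $\tau$ in $\mathrm{Aut}^+(\pi_1S)$. A homeomorphism of $Y$ fixing $\partial Y$ pointwise gives a homeomorphism of $S$, which has a unique lift fixing $\tilde c$ pointwise. This defines a homomorphism $\mathrm{Mod}(Y)\to\mathcal S$. It sends the $n$th powers of the two boundary twists, which are central, to $T_0$ and $T_1$.

Let $\mathcal M\le\mathrm{Mod}(Y)$ be the preimage of $\mathcal G$, which has finite index. The transfer of any homomorphism $\mathcal M\to\mathbb R$ is zero, because $H_1(\mathrm{Mod}(Y);\mathbb Z)$ is finite [Ko]. On central elements of $\mathrm{Mod}(Y)$ lying in $\mathcal M$, the transfer is multiplication by the index. So every homomorphism $\mathcal G\to\mathbb R$ vanishes on $T_0$ and $T_1$, and hence on $\tau$.

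**Step 2: null sets and fixed points.** Let $B\subset\mathbb A$ be a relatively compact $\mathcal G$-invariant Borel set. Then
$$G\mapsto\int_B(\xi G-\xi)\,d\mu$$
is a homomorphism whose value at $\tau$ is $\mu(B)$. By Step 1,
$$\text{every relatively compact $\mathcal G$-invariant Borel subset of $\mathbb A$ is null.}\tag{1}$$

Let $A\subset\mathbb A$ be the side of an essential simple loop that contains the end $e_0$. The flux
$$G\mapsto\int(1_{GA}-1_A)\,d\mu$$
is a homomorphism, independent of the loop. So $T$ has zero flux, as do its lifts to finite covers of $\mathbb A$. Since $\mu$ has full support, no essential simple loop in such a cover is disjoint from its image.

Let $j\in\{1,2,3\}$. Apply the Poincaré–Birkhoff theorem in a finite cover whose degree exceeds the maximal $\xi$-displacement of $\tau^{-j}T_0$. It shows that $\tau^{-j}T_0$ has a fixed point. Since this map has no fixed point on the boundary lines, its fixed set projects to a nonempty compact set $K_j\subset\mathbb A$. This set is $\mathcal G$-invariant.

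Put $K=K_1\cup K_2\cup K_3$. It is contained in the $\mathcal G$-invariant Borel set
$$R=\Big\{x\in\mathbb A:\ \lim_{k\to+\infty}\xi(T_0^k\tilde x)/k\ \text{ exists and lies in }(0,n)\Big\}.$$

**Step 3: confinement.** *For $i=0,1$ there is a $T$-invariant open disc $D_i\subset S^2$ with $e_i\in D_i$ and $e_{1-i}\notin\overline{D_i}$. It contains a compact $T$-invariant set $D_i'$ with $R\subset\operatorname{int}D_i'$.*

By symmetry, take $i=1$. Let $\Sigma=(\tilde S/H_0)\cup\{e,e'\}$ be the end compactification, where $e$ is the end beyond the image of $\tilde c$. Let $r:\mathbb A\to\tilde S/H_0$ be the covering map.

An element of $\mathcal M$ that is pseudo-Anosov on $Y$ gives an element of $\mathcal G$ normalizing $H_0$. The induced map of $\Sigma$, together with $\{e,e'\}$, is a pseudo-Anosov pair. The map of $\Sigma$ induced by $T_0$ commutes with it. It also acts trivially on $H_0$, so it is isotopic to the identity rel $\{e,e'\}$. By Theorem 2, it preserves every cell. Let $\pi:\Sigma\to\bar\Sigma$ be the quotient by the cells.

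Consider any closed disc in $\bar\Sigma$ that contains one of $\pi e,\pi e'$ in its interior $O$ and misses the other. By (T3), $\pi^{-1}O$ is an open disc about the corresponding end. It is invariant under the map induced by $T_0$. Call the components of its preimage in $\tilde S$ the *sheets* over $O$. They correspond bijectively to the boundary geodesics of $\Omega_0$ belonging to that end, and they have two properties.

* Each sheet is $T_0$-invariant. Indeed, it is determined by its stabilizer in $H_0$, and $T_0$ commutes with $H_0$.
* Each sheet lies within bounded distance of the half-plane beyond its geodesic. Indeed, $\pi^{-1}O$ has compact closure in a slightly larger disc of the same kind. That larger disc lifts homeomorphically to the corresponding annular cover with its end added.

Fix such an $O$ containing $\pi e$. Let $D_1$ be the image in $\mathbb A$ of the sheet belonging to $\tilde c$, together with $e_1$. Then $r$ identifies $D_1$ with $\pi^{-1}O$. Let $D_1'\subset D_1$ correspond to a smaller closed disc neighbourhood of $\pi e$.

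It remains to show that every $x\in R$ lies in the part of $D_1$ corresponding to the cell of $e$. Suppose $x\in\mathbb A$ does not lie there.

* If $\pi r(x)=\pi e$, then a lift $\tilde x$ lies in a different sheet over $O$.
* Otherwise, choose a disc $O'$ as above that contains both $\pi r(x)$ and $\pi e'$. Then $\tilde x$ lies in a sheet over $O'$.

In both cases the $T_0$-orbit of $\tilde x$ stays in a sheet belonging to a boundary geodesic of $\Omega_0$ other than $\tilde c$. Distinct lifts of $c$ have no common endpoint, so $\xi$ is bounded on that sheet. Hence $x\notin R$. This proves Step 3.

The set $D_0'\cap D_1'$ is compact in $\mathbb A$. So (1) gives
$$\mu(R)=0.\tag{2}$$

**Step 4: two $\mathcal G$-invariant discs.** Let $V_\varepsilon$ be the union of all $T$-iterates of the open $\varepsilon$-neighbourhood of $K$. We consider only $\varepsilon$ so small that $V_\varepsilon\subset D_0'\cap D_1'$. Each component $V$ of $V_\varepsilon$ meets some $K_j$, so it is $T$-invariant.

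Each such $V$ contains an essential loop, and hence separates $e_0$ from $e_1$. Otherwise $V$ lifts homeomorphically to a $\tau^{-j}T_0$-invariant set of finite positive measure. By Poincaré recurrence and Birkhoff's ergodic theorem, the limit defining $R$ then equals $j$ almost everywhere on $V$. This contradicts (2).

Let $U_i^\varepsilon$ be the component of $S^2\setminus\overline{V_\varepsilon}$ containing $e_i$. The sets $U_0^\varepsilon$ and $U_1^\varepsilon$ are disjoint.

They are also simply connected. Let $J\subset U_i^\varepsilon$ be a Jordan curve, and let $\Delta$ be its complementary disc not containing $e_{1-i}$. The set $U_i^\varepsilon\cup(S^2\setminus\Delta)$ is connected and contains both ends. So $\Delta$ contains no component of $V_\varepsilon$, and therefore $\Delta\subset U_i^\varepsilon$.

The increasing unions $U_i=\bigcup_\varepsilon U_i^\varepsilon$ are thus disjoint open discs that miss $K$. They are $\mathcal G$-invariant, because for every $G\in\mathcal G$ and every $\varepsilon$ there is $\varepsilon'$ with $V_{\varepsilon'}\subset GV_\varepsilon$.

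By (1), the compact set $S^2\setminus(U_0\cup U_1)$ is null, and so has empty interior. Hence $K\subset\partial U_0\cup\partial U_1$. One of these two frontiers, say $\partial U_0$, meets both $K_j$ and $K_{j'}$ for some $j\ne j'$ in $\{1,2,3\}$.

**Step 5: contradiction.** The nonseparating continuum $S^2\setminus D_{1-i}$ contains $e_i$ and misses $\overline{V_\varepsilon}$, so it lies in $U_i$. Collapse each of these two continua to a point. This leaves $\partial U_0$ unchanged and replaces $\mathbb A$ by the $T$-invariant essential annulus $D_0\cap D_1$, which has finite measure.

Take the threefold cover of the resulting sphere, branched at the two collapsed points. The disc $U_0$ gives an open disc $U$ that contains one branch point and whose closure misses the other.

The maps induced on this cover by $\tau^{-j}T_0$ and $\tau^{-j'}T_0$ preserve a finite measure of full support, so they are nonwandering. Each preserves $U$ and has a fixed point in $\partial U$. By [KLN], both have prime end rotation number zero. Since they commute, $\tau^{j-j'}$ also has prime end rotation number zero.

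But $\tau^{j-j'}$ acts on the prime end compactification of $U$ as a homeomorphism of order three. It is therefore conjugate to a rotation, and its rotation number is $\pm1/3$. This contradiction proves Theorem 5. ∎
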